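\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Mean Convex Fill-ins of Riemann Surfaces and\\ the Dimension of Schottky Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Miao asked whether every closed null-cobordant Riemannian manifold bounds a compact manifold with nonnegative scalar curvature and positive mean curvature. The known counterexamples exclude only fillings that induce a given spin structure. We answer the question in the negative with no condition on the filling. Using the relative Yamabe constant, we show that a surface with such a filling is uniformized by a Schottky group whose limit set has dimension less than one. We then prove that for most covers of a hyperbolic surface of large injectivity radius, every Schottky uniformization has dimension greater than one.
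\end{abstract}

\section{Introduction}

\head{1.1. Motivation.} There are two existence problems for metrics with scalar curvature $R\ge0$ and boundary mean curvature $H\ge 0$. In the first, the manifold is given and the boundary metric is free. For $R>0$, $H>0$ this problem was solved in dimension three by Carlotto and Li \cite{CL}, and it is studied in higher dimensions in \cite{RW,Fr}.

In the second, the boundary metric is given and the manifold is free. This problem is basic for quasi-local mass: the mass of Mantoulidis and Miao \cite{MM} is defined through a supremum over mean convex fillings. We show that there may be no filling at all.

\head{1.2. Conventions.} Throughout, $W$ is a compact connected smooth $3$-manifold with boundary. It may be non-orientable, and its boundary may be disconnected. The mean curvature is the sum of the principal curvatures, and is positive for a Euclidean ball. The letter $\Sigma$ denotes a closed connected Riemann surface of genus $m\ge2$, with its hyperbolic metric.

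\head{1.3. Mean convex fill-ins.} Shi, Wang and Wei \cite{SWW} proved that every metric on the boundary of a compact manifold of dimension at least three extends to a metric with $R>0$. Their construction does not give $H>0$. Miao \cite{Mi} proved that $H$ cannot be everywhere too large, and raised the following question.

\medskip\noindent
$\bullet$ {\sl Does every closed null-cobordant Riemannian manifold have a fill-in with $R\ge0$ and $H>0$?}
\medskip

Cecchini, Hirsch and Zeidler \cite{CHZ} gave a negative answer for spin fill-ins. The obstruction is a harmonic spinor on the boundary; see also \cite{HMZ}. It says nothing about a filling that is not spin or that induces another spin structure. To our knowledge, the question as stated has remained open.

\head{1.4. Schottky uniformizations.} Each identification of $\Sigma$ with the boundary of a handlebody gives a Schottky group $\Gamma$ with $\Sigma=\Omega/\Gamma$. Let $\delta(\Gamma)$ be the Hausdorff dimension of its limit set. It is an old question whether one can always choose the handlebody so that $\delta(\Gamma)<1$. In that case the classical Poincar\'e series for abelian differentials converge absolutely.

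\head{1.5. Main results.} Fix a closed hyperbolic Riemann surface $\Sigma_0$. We say that {\sl most covers of $\Sigma_0$} have a property if the proportion of index $n$ subgroups of $\pi_1\Sigma_0$ whose cover has it tends to $1$ as $n\to\infty$. By residual finiteness, there are surfaces $\Sigma_0$ of arbitrarily large injectivity radius.

\head{Theorem A.} {\sl There is $r_0$ with the following property. If $\Sigma_0$ has injectivity radius at least $r_0$, then for most covers $\Sigma$ of $\Sigma_0$, no compact Riemannian $3$-manifold with $R\ge0$ and $H\ge0$ has a boundary component conformally equivalent to $\Sigma$.}
\medskip

Thus Miao's question has a negative answer for every metric in the conformal class of such a surface. Theorem A follows from the next two results.

\head{Theorem B.} {\sl Let $W$ have a metric with $R\ge0$ and $H\ge0$, and let $\Sigma$ be an orientable boundary component of genus at least two, with the induced conformal structure. Then the kernel of $\pi_1\Sigma\to\pi_1W$ defines a Schottky uniformization $\Gamma$ of $\Sigma$, and $\delta(\Gamma)\le1$. The inequality is strict unless $R\equiv0$ and $H\equiv0$.}

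\head{Theorem C.} {\sl There are $s_0>1$ and $r_0$ with the following property. If $\Sigma_0$ has injectivity radius at least $r_0$, then for most covers $\Sigma$ of $\Sigma_0$, every Schottky uniformization $\Gamma$ of $\Sigma$ has $\delta(\Gamma)\ge s_0$.}
\medskip

Every Riemann surface embeds conformally in $\mathbb R^3$ \cite{Ga}. The mean convex version of this statement fails on an open set.

\head{Corollary D.} {\sl For infinitely many $m$, the moduli space of genus $m$ contains a nonempty open set of surfaces $\Sigma$ such that:
\begin{enumerate}
\item[(i)] every conformal $3$-manifold having $\Sigma$ as a boundary component has negative relative Yamabe constant;
\item[(ii)] $\Sigma$ is not conformal to an embedded surface in $\mathbb R^3$ with $H\ge0$;
\item[(iii)] $\Sigma$ is not conformal to a two-sided embedded minimal surface in a closed $3$-manifold with $R\ge0$.
\end{enumerate}}

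\head{1.6. Sources of the method.} Akutagawa and Botvinnik \cite{AB1,AB2} replace a pointwise boundary condition by positivity of the relative Yamabe constant, and recover a strong pointwise condition from a first eigenfunction and a slowly varying cut-off. They treat boundaries of positive Yamabe type. We study the same positivity for boundaries of negative type, and use a first eigenfunction in Claim \ref{sign} to pass from it to $R>0$ and $H>0$.

Theorem B is an analog of the Schoen--Yau bound for conformally flat manifolds \cite{SY}, but here the metric is arbitrary. That small dimension forces round limit sets is the theme of Bowen \cite{Bo} and Bishop--Jones \cite{BJ}. The series in Section 4 are of the kind used by Sullivan \cite{Su} and Nayatani \cite{Na}. The volume estimate there is related to Canary's \cite{Ca}. The counting in Section 5 follows Kahn--Markovi\'c \cite{KM} and Guth--Parlier--Young \cite{GPY}.

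\head{1.7. Important remark.} The preprint \cite{Hou} asserts that every closed Riemann surface has a Schottky uniformization with $\delta<1$. Theorem C contradicts that assertion. Our proof gives no explicit genus. It also leaves Miao's question open for the two-sphere, and for boundaries of higher dimension.

\head{1.8. Organization of the paper.} Section 2 contains the conformal geometry and the proof of Theorem B. The main technical theorem is stated in Section 3 and proved in Section 4. In Section 5 we count covers and complete the proofs. Section 6 lists some problems.

\section{Some conformal geometry}

\head{2.1. The relative Yamabe constant.} For a metric $\bar g$ on $W$ put
\[
E(u)=\int_W(8|du|^2+Ru^2)+2\int_{\p W}Hu^2,\qquad
Y(W,[\bar g])=\inf_{u\ne0}\frac{E(u)}{\|u\|_{L^6(W)}^2}.
\]
This is the relative Yamabe constant of \cite{AB2}. There the infimum is taken over metrics with minimal boundary. The value is the same, because the normal derivative of $u$ can be prescribed by a change that is small in $H^1$.

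\begin{Claim}\label{sign}
The class $[\bar g]$ contains a metric for which $R$ and $H$ everywhere have the sign of $Y(W,[\bar g])$. If $R_{\bar g}\ge0$ and $H_{\bar g}\ge0$, then $Y(W,[\bar g])\ge0$, with equality only if both vanish identically.
\end{Claim}

\begin{proof}
Let $\lambda(\bar g)$ be the minimum of $E(u)$ subject to $\int_Wu^2+\int_{\p W}u^2=1$. A minimizer $u$ is smooth and positive, and satisfies
\[
-8\Delta u+Ru=\lambda u,\qquad 8\p_\nu u+2Hu=\lambda u,
\]
where $\nu$ is the outer normal. The metric $u^4\bar g$ has $R=\lambda u^{-4}$ and $H=\frac12\lambda u^{-2}$. Computing $E$ in this metric and using the Sobolev inequality, we see that $Y$ and $\lambda$ have the same sign.

If $R_{\bar g},H_{\bar g}\ge0$, then $\lambda\ge0$. If also $\lambda=0$, then $u$ is constant and both curvatures vanish.
\end{proof}

\head{2.2. Schottky groups.} For a Schottky group $\Gamma$, let $\Lambda\subset\CC$ be the limit set and $\Omega=\CC\setminus\Lambda$. Write $\rho(z)|dz|$ for the hyperbolic metric of $\Omega$. The following facts are classical; see \cite{Ma,Su,Ah}.

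\begin{Fact}\label{schottky}
Let $\Sigma$ be the boundary of a handlebody $P$.
\begin{enumerate}
\item[(i)] The cover associated with $\ker(\pi_1\Sigma\to\pi_1P)$ is conformally $\Omega\to\Omega/\Gamma$, for a Schottky group $\Gamma$ that is unique up to conjugacy.
\item[(ii)] For $p\in\Omega$, the number $\delta(\Gamma)$ is the exponent of convergence of $\sum_\gamma|\gamma'(p)|^s$, where derivatives are spherical.
\item[(iii)] A $K$-quasiconformal change of the conformal structure on $\Sigma$ multiplies $\delta(\Gamma)$ by a factor in $[K^{-1},K]$.
\end{enumerate}
\end{Fact}

In (iii), the two groups are conjugate by a $K$-quasiconformal map of the sphere. This map and its inverse are $1/K$-H\"older.

\head{2.3. Two theorems on mean convex boundaries.} Let $\mathcal R^+(W)$ be the space of metrics with $R>0$ and $H>0$.

\begin{Fact}[\cite{CL}]\label{cl}
Suppose that $W$ is orientable and $\mathcal R^+(W)\neq\emptyset$. Then $W$ is an interior connected sum of handlebodies (balls included), spherical space forms and copies of $S^2\times S^1$. Moreover, $\mathcal R^+(W)/\mathrm{Diff}(W)$ is path-connected.
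\end{Fact}

\begin{Fact}[\cite{HMZ}]\label{hmz}
On a compact spin $3$-manifold with $R\ge0$ and $H>0$, every eigenvalue of the Dirac operator of the boundary has absolute value at least $\frac12\min H$.
\end{Fact}

In the situation of Fact \ref{cl}, each boundary component $\Sigma$ bounds a handlebody summand $P$, and $\pi_1P$ injects into $\pi_1W$. So a metric on $W$ determines a Schottky group $\Gamma$ for each boundary component of genus at least two.

\head{2.4. The Dirac operator on the Schottky cover.}

\begin{Claim}\label{gap}
Let $W$ be orientable and $\bar g\in\mathcal R^+(W)$. If $\delta(\Gamma)\le1$, then $\delta(\Gamma)<1$.
\end{Claim}

\begin{proof}
Choose a spin structure on $W$. The domain $\Omega$ is a boundary component of the universal cover $\widetilde W$. The group $H_1(\Omega)$ is generated by lifted meridians, and these bound properly embedded discs in $\widetilde W$. So the induced spin structure on $\Omega$ is the restriction of the one on $\CC$. Positive spinors are therefore expressions $f\,dz^{1/2}$, and the Dirac operator acts on them as $\bar\p$.

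The group $\pi_1W$ is residually finite by Fact \ref{cl}. Hence every compact subset of $\widetilde W$ embeds in a finite cover of $W$. Fact \ref{hmz} applies to all these covers with the same constant. Since the induced metric on $\Sigma$ is uniformly equivalent to the hyperbolic one, there is $c>0$ such that
\begin{equation}\label{hardy}
\int_\Omega|\bar\p f|^2\rho^{-1}\,dx\,dy\ \ge\ c\int_\Omega|f|^2\rho\,dx\,dy
\end{equation}
for compactly supported $f$. By completeness of the hyperbolic metric, \eqref{hardy} holds for every locally Lipschitz $f$ for which both sides are finite.

Arrange that $\infty\in\Omega$, and take $\chi\in C_c^\infty(\mathbb C)$ equal to $1$ near $\Lambda$. The universal covering map of $\Omega$ is injective on balls of a fixed radius. The Koebe distortion theorem therefore gives $|\nabla\log\rho|\le C\rho$ on $\Omega\cap\operatorname{supp}\chi$, where the gradient is Euclidean. On the translate by $\gamma$ of a compact fundamental domain, $\rho$ is comparable to $|\gamma'(p)|^{-1}$ and the area is comparable to $|\gamma'(p)|^2$, with finitely many exceptions. Thus
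\begin{equation}\label{series}
\int_\Omega\chi^2\rho^{2-s}\,dx\,dy<\infty\quad\Longleftrightarrow\quad\sum_\gamma|\gamma'(p)|^s<\infty .
\end{equation}

For $a,T>0$ put $\phi_T=\min(\rho^a,T^{2a}\rho^{-a})$ and $f=\chi\phi_T$. Since $\delta(\Gamma)<1+2a$, the integral $I_T=\int|f|^2\rho$ is finite. We have $|\nabla\phi_T|\le Ca\rho\,\phi_T$ on the support of $\chi$, and $\bar\p\chi$ has compact support in $\Omega$. So \eqref{hardy} gives
\[
cI_T\le C_1a^2I_T+C_2,
\]
where $C_1$ is independent of $a,T$, and $C_2$ is independent of $T$. Fix $a$ with $C_1a^2<c$ and let $T\to\infty$. We obtain $\int\chi^2\rho^{1+2a}<\infty$. By \eqref{series}, $\delta(\Gamma)\le1-2a$.
\end{proof}

\head{2.5. Proof of Theorem B.} The surface $\Sigma$ lifts to the orientation cover of $W$, and the kernel in the statement does not change. So we may assume that $W$ is orientable.

\medskip\noindent
$\bullet$ {\sl The case $Y(W,[\bar g])>0$.} By Claim \ref{sign} we may take $\bar g\in\mathcal R^+(W)$. Let $\mathcal U\subset\mathcal R^+(W)$ consist of the metrics with $\delta<1$ on all boundary components of genus at least two. This set is invariant under diffeomorphisms. It is open by Fact \ref{schottky}(iii), and closed by the same fact and Claim \ref{gap}. By Fact \ref{cl}, it remains to show that $\mathcal U\ne\emptyset$.

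Each handlebody has the form $(\HH^3\cup\Omega')/\Gamma'$ with $\delta(\Gamma')<1/2$: take a Schottky group defined by very small circles. Regard $\HH^3$ as a hemisphere of the round sphere $(S^3,g_0)$, and put $u=\sum_{\gamma\in\Gamma'}|\gamma'|^{1/2}$ off the limit set. The conformal Laplacian is positive on each term, so $u^4g_0$ has $R>0$. This metric is invariant under $\Gamma'$ and under reflection in the equator. It descends to the handlebody and has $H=0$.

Now take interior connected sums \cite{GL} as prescribed by Fact \ref{cl}, and apply Claim \ref{sign}. Neither operation changes the conformal structure of the boundary. The resulting metric lies in $\mathcal U$.

\medskip\noindent
$\bullet$ {\sl The case $R\equiv0$, $H\equiv0$.} Here $\lambda(\bar g)=0$ is a simple eigenvalue with constant eigenfunction. Its first variation is a positive multiple of the first variation of $\int_WR+2\int_{\p W}H$. This vanishes in all directions only if $\bar g$ is Ricci-flat and $\p W$ is totally geodesic. In that event $\Sigma$ would be flat, which is impossible in genus at least two.

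So $\bar g$ is a limit of metrics with $Y>0$. The first case and Fact \ref{schottky}(iii) give $\delta(\Gamma)\le1$. By Claim \ref{sign} there are no other cases. \qed

\section{Main technical theorem: outline of the proof}

\head{3.1. Setting.} Let $\Sigma=\Omega/\Gamma$ be a Schottky uniformization, and let $A=4\pi(m-1)$ be the area of $\Sigma$. Unless stated otherwise, lengths, areas and Laplacians on $\Omega$ and $\Sigma$ are hyperbolic. Let $\D$ be the unit disc.

A point $x\in\Omega$ is {\sl $\varepsilon$-flat} if there is a M\"obius coordinate in which $x=0$ and the spherical Hausdorff distance from $\Lambda$ to $\p\D$ is less than $\varepsilon$. The condition is open and $\Gamma$-invariant, so it makes sense on $\Sigma$.

\begin{Theorem}\label{main}
For every $\varepsilon>0$ there are $r<\infty$ and $s>1$ with the following property. If $\Sigma$ has injectivity radius at least $r$ and $\delta(\Gamma)<s$, then the $\varepsilon$-flat points of $\Sigma$ have area at least $(1-\varepsilon)A$.
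\end{Theorem}

\head{3.2. Outline of the proof of Theorem \ref{main}.} There are three steps.

\head{Step 1.} The terms of the Poincar\'e series give a partition of unity on $\Omega$. We compute the mean square of its logarithmic gradients, and bound their mean length from below by an isoperimetric inequality. The two values nearly agree, so the gradients have length close to $1$.

\head{Step 2.} In a limit based at typical points, the length is exactly $1$. This forces the side of $\Omega$ containing the base point to become a round disc.

\head{Step 3.} The divergence theorem shows that the convex core has volume $o(A)$. Hence the other side becomes a round disc too.

\section{Proof of Theorem \ref{main}}

\head{Step 1.} Let $\Sigma$ have injectivity radius at least $r\ge1$, and let $\delta(\Gamma)<s$ with $1<s\le3/2$.

\begin{Claim}\label{cheeger}
Every $f\in W^{1,1}(\Omega)$ satisfies $\int_\Omega|f|\le(1+\pi/r)\int_\Omega|df|$.
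\end{Claim}

\begin{proof}
By completeness and the coarea formula, it suffices to prove $\Area(U)\le(1+\pi/r)L$ for a compact connected smooth domain $U$ with boundary length $L$. If $U$ lies in a topological disc, it lifts to $\HH^2$, where $\Area(U)\le L$.

Otherwise, add to $U$ all complementary discs. Then its $j$ boundary curves are essential, so $L\ge2rj$. As $U$ is planar, $\chi(U)=2-j$. Lift $U$ to the cover associated with $\pi_1U$. This cover consists of funnels and a convex core of area $2\pi(j-2)$.

Let $t$ be the distance from the core. The field $\tanh(t)\nabla t$ has length at most $1$, vanishes on the core, and has divergence $1$ outside it. Therefore $\Area(U)\le2\pi(j-2)+L\le(1+\pi/r)L$.
\end{proof}

Fix $p\in\Omega$. Let $[z,\xi]$ denote chordal distance, and let $\varrho$ be the ratio of the hyperbolic length element to the spherical one. Define
\[
u_\gamma(z)=s\log\frac{|\gamma'(p)|}{\varrho(z)\,[z,\gamma p]^2},\qquad
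P=\sum_{\gamma\in\Gamma}e^{u_\gamma},\qquad
q_\gamma=\frac{e^{u_\gamma}}P,\qquad
Z_\gamma=d\log q_\gamma .
\]
The series converges smoothly on compact subsets of $\Omega\setminus\Gamma p$.

A M\"obius map $\alpha$ satisfies $[\alpha z,\alpha\xi]^2=|\alpha'(z)|\,|\alpha'(\xi)|\,[z,\xi]^2$. Hence $u_{\alpha\gamma}\circ\alpha=u_\gamma$ for $\alpha\in\Gamma$, and $P$ descends to $\Sigma\setminus\{p\}$. The same identity shows that $q_\gamma$ and $Z_\gamma$ do not depend on the M\"obius coordinate. Put
\[
J=\sum_\gamma q_\gamma\,(|Z_\gamma|-1)^2 .
\]

\begin{Claim}\label{defect}
We have
\[
\frac1A\int_\Sigma J\ \le\ s+1-\frac2{1+\pi/r}+\frac{4\pi s}A .
\]
\end{Claim}

\begin{proof}
In a planar coordinate, $u_\gamma+s\log\rho$ is harmonic away from $\gamma p$. Thus $\Delta u_\gamma=-s$ there, and
\[
\Delta\log P=\sum_\gamma q_\gamma|Z_\gamma|^2-s\qquad\text{on }\Sigma\setminus\{p\}.
\]
At $p$, the function $\log P$ has the singularity $-2s\log|z-p|$. Integration gives
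\[
\int_\Sigma\sum_\gamma q_\gamma|Z_\gamma|^2=sA+4\pi s .
\]
The function $q_1$ belonging to the identity extends continuously across $\Gamma p$. Unfolding gives
\[
\int_\Omega q_1=A,\qquad\int_\Omega|dq_1|=\int_\Sigma\sum_\gamma q_\gamma|Z_\gamma|<\infty .
\]
By Claim \ref{cheeger}, the last integral is at least $A/(1+\pi/r)$. Now expand the square in $J$.
\end{proof}

Let $\mu$ be the probability measure proportional to $\sum_\gamma|\gamma'(p)|^s\delta_{\gamma p}$. For $z$ outside its support, let $\mu^z$ be the probability measure proportional to $[z,\xi]^{-2s}d\mu(\xi)$. Then $q_\gamma(z)=\mu^z(\{\gamma p\})$. For $z\ne\infty$, differentiation gives
\begin{equation}\label{J}
J(z)=\int\left(\frac{2s}{\rho(z)}\left|\frac1{z-\xi}-a(z)\right|-1\right)^2d\mu^z(\xi),
\qquad a(z)=\int\frac{d\mu^z(\xi)}{z-\xi}.
\end{equation}

\head{Step 2.} Suppose that Theorem \ref{main} fails for some $\varepsilon$. Take counterexamples $\Sigma_k=\Omega_k/\Gamma_k$ with $r_k\to\infty$ and $s_k\downarrow1$. Then $A_k\to\infty$, and the mean of $J_k$ tends to zero by Claim \ref{defect}.

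Let $R_k\to\infty$ sufficiently slowly. By Fubini's theorem and Chebyshev's inequality, there are sets $T_k\subset\Sigma_k$ with $\Area(T_k)/A_k\to1$ such that, uniformly for $x\in T_k$,
\begin{equation}\label{typical}
d(x,p_k)>R_k,\qquad\int_{B(x,R_k)}J_k\longrightarrow0 .
\end{equation}

\begin{Claim}\label{oneside}
Let $x_k\in T_k$. After passing to a subsequence, there are M\"obius coordinates with $x_k=0$ in which $\mu_k\to\mu$ weakly and $\Lambda_k\to\Lambda_\infty$ in Hausdorff distance, where
\[
\operatorname{supp}\mu\subset\p\D\subset\Lambda_\infty\subset\CC\setminus\D .
\]
\end{Claim}

\begin{proof}
Let $F_k:\D\to\Omega_k$ be a universal covering map with $F_k(0)=x_k$. Choose the coordinate so that $F_k(0)=0$, $F_k'(0)=1$ and $F_k''(0)=0$. The map $F_k$ is injective on the hyperbolic ball of radius $r_k$. By the area theorem, applied to $1/F_k$, a subsequence converges to a univalent meromorphic function $F$ on $\D$.

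Put $G=F(\D)$. Every compact subset of $G$ eventually lies in $\Omega_k$, and $\rho_k\to\rho_G$ there. We may assume that $\mu_k$ and $\Lambda_k$ converge. By \eqref{typical}, the support of $\mu$ misses $G$, and the limit of \eqref{J} vanishes on $G$. Thus
\begin{equation}\label{circle}
\left|\frac1{z-\xi}-a(z)\right|=\frac{\rho_G(z)}2
\qquad\text{for }z\in G\setminus\{\infty\},\ \xi\in\operatorname{supp}\mu .
\end{equation}

For fixed $z$, this equation defines a circle $C_z$ that does not pass through $z$. The disc bounded by $C_z$ and containing $z$ has hyperbolic density $\rho_G(z)$ at $z$. Indeed, the exterior of a circle of radius $t$ in the $w$-plane has density $2t$ at infinity in the coordinate $1/w$.

The support of $\mu$ is not a single point, since $\rho_G>0$. If it consisted of two points, \eqref{circle} would force $\mu^z$ to give them equal mass for all $z$ in an open set. This is impossible, because the ratio of the distances from $z$ to the two points is not locally constant.

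So the support has at least three points, and $C_z$ does not depend on $z$. It follows that $G$ lies in a round disc with the same hyperbolic density. By the Schwarz lemma, $G$ is that disc. Then $F$ is a M\"obius map, and our normalization makes it the identity.

We have shown that $\operatorname{supp}\mu\subset\p\D$ and $\Lambda_\infty\cap\D=\emptyset$. If a point of $\p\D$ were not in $\Lambda_\infty$, the densities $\rho_k$ would be uniformly bounded near it. This contradicts $\rho_k\to\rho_\D$ on $\D$.
\end{proof}

\head{Step 3.} Let $\mathcal H\subset\HH^3$ be the convex hull of $\Lambda$, and let $\mathcal C=\mathcal H/\Gamma$ be the convex core. For $y\in\HH^3$, let $v_y$ be the visual metric of curvature $1$ on $\CC$. For $z\in\Omega$, let $\Pi(z)$ be the first point of $\mathcal H$ met by expanding horoballs based at $z$. Let $n(z)$ be the unit vector at $\Pi(z)$ pointing toward $z$.

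\begin{Fact}[\cite{KP,BC}]\label{retract}
The map $\Pi:\Omega\to\p\mathcal H$ is onto. It is $1$-Lipschitz for the Thurston metric $\tau(z)=v_{\Pi(z)}(z)$. The density $\tau(z)$ is the least hyperbolic density at $z$ of a round disc in $\Omega$ containing $z$.
\end{Fact}

Since $r\ge1$, the Schwarz lemma and the Koebe theorem give
\begin{equation}\label{tau}
\rho\le\tau\le C\rho
\end{equation}
with an absolute constant $C$.

\begin{Claim}\label{volume}
We have $\Vol(\mathcal C_k)/A_k\to0$.
\end{Claim}

\begin{proof}
Let $\mathcal P(y,\xi)$ be the density of $v_y$ with respect to the spherical length element, and put
\[
h(y)=\int\mathcal P(y,\xi)^s\,d\mu(\xi).
\]
This function is $\Gamma$-invariant. It satisfies $\Delta h=s(s-2)h$ and $|\nabla\log h|\le s$ on $\HH^3$. In particular,
\[
-\Delta\log h\ge s(2-s)\ge3/4 .
\]
Define $\theta(z)=|\langle\nabla\log h(\Pi(z)),n(z)\rangle|$, a bounded function on $\Sigma$.

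Suppose that $\mathcal C$ has interior. At almost every point of $\p\mathcal C$ the supporting plane is unique, and the outer normal equals $n(z)$ for a preimage $z$. The divergence theorem, Fact \ref{retract} and \eqref{tau} give
\begin{equation}\label{flux}
\Vol(\mathcal C)\le C\int_\Sigma\theta .
\end{equation}
If $\mathcal C$ has no interior, \eqref{flux} is trivial.

Take $x_k\in T_k$ and apply Claim \ref{oneside}. The hulls $\mathcal H_k$ converge on compact sets to the hull of $\Lambda_\infty$. This hull contains the plane $Q$ spanned by $\p\D$, and lies on the side of $Q$ opposite to $\D$. So $\Pi_k(x_k)$ tends to a point $o\in Q$, and $n_k(x_k)$ tends to a normal of $Q$.

The functions $h_k$ converge locally smoothly. Their limit is invariant under reflection in $Q$, because $\operatorname{supp}\mu\subset\p\D$. Hence $\theta_k(x_k)\to0$ along the subsequence. As the points $x_k$ were arbitrary, $\theta_k\to0$ uniformly on $T_k$. The claim follows from \eqref{flux}.
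\end{proof}

To finish, put $V(z)=\Vol(\mathcal H\cap B(\Pi(z),1))$. If $d(\Pi(z),y)<1$, then $\rho(z)\le\tau(z)\le e\,v_y(z)$. For fixed $y$, the set of such $z$ therefore has hyperbolic area at most $4\pi e^2$. Unfolding gives
\[
\int_\Sigma V\le4\pi e^2\Vol(\mathcal C).
\]
By Claim \ref{volume}, we can shrink $T_k$ so that $V_k\to0$ uniformly on $T_k$ and still $\Area(T_k)/A_k\to1$.

For large $k$, choose $x_k\in T_k$ that is not $\varepsilon$-flat, and apply Claim \ref{oneside}. The hull of $\Lambda_\infty$ contains $Q$ and has zero volume in $B(o,1)$. A convex set containing $Q$ and a point outside $Q$ has positive volume in that ball. So $\Lambda_\infty=\p\D$, and $x_k$ is $\varepsilon$-flat for large $k$. This contradiction proves Theorem \ref{main}. \qed

\section{Some topology}

We show that a surface with many flat points is combinatorially close to a double cover. Such surfaces are too few to account for most covers of $\Sigma_0$.

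In this section $\Sigma$ has injectivity radius at least $1000$, and ``flat'' means $\varepsilon$-flat. The letter $C$ denotes absolute constants. The symbol $o(1)$ denotes a quantity tending to zero with $\varepsilon$, uniformly in $\Sigma$ and $\Gamma$.

\head{5.1. Local reflections.} For each flat point $x$, choose a coordinate as in the definition, equivariantly under $\Gamma$. Let $\sigma_x$ be reflection in the unit circle of this coordinate. Put
\[
B_x=B(x,100)\cup\sigma_xB(x,100).
\]

\begin{Claim}\label{reflect}
For small $\varepsilon$, the set $B_x$ lies in $\Omega$, and the following hold.
\begin{enumerate}
\item[(a)] On each of its two pieces, $\sigma_x$ changes distances by $o(1)$.
\item[(b)] If $z\in B_x\cap B_y$, then $d(\sigma_xz,\sigma_yz)=o(1)$.
\item[(c)] The images of $x$ and $\sigma_xx$ in $\Sigma$ are at distance greater than $300$.
\end{enumerate}
\end{Claim}

\begin{proof}
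Consider a sequence with $\varepsilon\to0$, in the coordinate of $x$. Then $\Lambda\to\p\D$. The densities $\rho$ converge locally uniformly to those of the two complementary discs. The upper bound is the Schwarz lemma. The lower bound follows from Montel's theorem, since limits of the universal covering maps omit $\p\D$. This proves that $B_x\subset\Omega$, and gives (a).

In (b), the change from the coordinate of $x$ to that of $y$ is an isometry of the hyperbolic metrics. It takes the point $z$, which stays away from $\p\D$, to a point that stays away from $\p\D$. So these maps subconverge to a M\"obius map preserving $\p\D$. Such a map commutes with the reflection, which proves (b).

If (c) fails, there are $\gamma\in\Gamma$ with $d(\gamma\sigma_xx,x)\le300$. As before, these elements subconverge to a M\"obius map preserving $\p\D$. The limit exchanges the two discs. It acts on the plane spanned by $\p\D$ and moves the foot point of $x$ by at most $300$. Thus $d(\gamma^2x,x)\le600+o(1)$. The injectivity radius forces $\gamma^2=1$, while $\gamma\ne1$. This is impossible in a free group.
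\end{proof}

By (c), the set $B_x$ embeds in $\Sigma$. We regard $\sigma_x$ as an involution of its image.

\head{5.2. An almost symmetric triangulation.}

\begin{Claim}\label{triang}
Let $\varepsilon$ be small, and suppose that the flat points have area at least $(1-\varepsilon)A$. Then $\Sigma$ has a geodesic triangulation with at most $Cm$ triangles and with edges of length at most $4$. All but at most $C\varepsilon m$ triangles form a subcomplex $X$ with a free simplicial involution $\iota$.
\end{Claim}

\begin{proof}
We choose a net that avoids nearly cocircular quadruples, as in \cite{BDG}. Here a circle means any curve of constant geodesic curvature, considered in a lift to $\HH^2$.

The first points are chosen in pairs. Given a small absolute constant $\eta>0$, call $z$ {\sl admissible} if:
\begin{itemize}
\item $z$ is within distance $30$ of a flat point $x$;
\item $z$ is at distance at least $1$ from all points already chosen;
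\item $z$ is at distance at least $\eta$ from every circle through three chosen points of $B(z,10)$.
\end{itemize}
As long as an admissible $z$ exists, add $z$ and its partner $\iota z=\sigma_xz$. Set $\iota(\iota z)=z$.

By Claim \ref{reflect}(b), the partners of the chosen points near $\sigma_xz$ are their images under $\sigma_x$, up to $o(1)$. So $\iota z$ satisfies the last two conditions with $0.9$, $\eta/2$ and $9$ in place of $1$, $\eta$ and $10$. These errors do not accumulate, since each comparison is made with the admissible point $z$. The chosen set is therefore $0.9$-separated, and the process stops.

Only boundedly many circles are relevant to a given ball of radius $0.1$. Fix $\eta$ so small that their $\eta$-neighborhoods cannot cover this ball. At the end, every point within $29$ of a flat point $x$ is then within $1.1$ of a chosen point. By reflection, every point within $28$ of $\sigma_xx$ is within $1.2$ of a chosen point.

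Next add unpaired points, each at distance at least $2$ from all earlier ones, until no more can be added. None of them lies within $28$ of a flat point $x$ or of $\sigma_xx$.

Take the Delaunay decomposition of the resulting net, and subdivide any non-triangular cells by diagonals. Each triangle has $0.9$-separated vertices on a circle of radius at most $2$. So its edges have length at most $4$, and its area is bounded below by an absolute constant.

Let a triangle contain a flat point $x$. For small $\varepsilon$, the partners of its vertices span a Delaunay triangle. To see this, let $\varepsilon\to0$. The net points near $x$ and near $\sigma_xx$ subconverge to isometric configurations. By the choice of $\eta$, no four of their points lie on a circle of radius at most $2$. Hence the limiting circumdisc contains only the three vertices in its closure. The corresponding disc is therefore empty on both sides for small $\varepsilon$.

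Let $X$ be the union of the triangles containing flat points and of their partners. The pairing defines a simplicial involution of $X$, which is free by Claim \ref{reflect}(c). The remaining triangles contain no flat points, so their number is at most $C\varepsilon m$.
\end{proof}

\head{5.3. Counting covers.} Fix $\Sigma_0$ of genus $m_0$ and injectivity radius at least $1000$. A cover of degree $n$ has genus $m=n(m_0-1)+1$. We write $C_0$ for constants that may depend on $\Sigma_0$.

\begin{Fact}[\cite{MP}]\label{count}
The number of index $n$ subgroups of $\pi_1\Sigma_0$ is asymptotic to $2n\,(n!)^{2m_0-2}$. In particular, it is at least $C_0^{-m}m^{2m}$ for large $n$.
\end{Fact}

\begin{Claim}\label{few}
For a sufficiently small absolute $\varepsilon$, at most $C_0^m\,m^{3m/2}$ of these subgroups have covers with a triangulation as in Claim \ref{triang}.
\end{Claim}

\begin{proof}
Let $b\le C\varepsilon m$ be the number of triangles outside $X$. Form the dual graph of $X$, joining triangles that share an edge. It has at most $3b+1$ components, and $\iota$ acts freely on it. Choose a spanning forest in its quotient, and lift this forest.

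Delete from the $1$-skeleton of $\Sigma$ the edges crossed by the lifted forest. Call the remaining graph $K$. Its complement consists of $f\le2(3b+1)+b$ open discs. Thus $K$ is connected, $\pi_1K\to\pi_1\Sigma$ is onto, and $\chi(K)=2-2m-f$.

The subgraph $K_0=K\cap X$ is invariant under $\iota$. We recover $K$ from it by adding at most $3b$ vertices and $3b$ edges. So $K_0$ has at most $3b+1$ components, and $\chi(K_0)\ge\chi(K)-3b$. Since $\chi(K_0/\iota)=\chi(K_0)/2$, the first Betti number of $K_0/\iota$ satisfies
\[
\beta\le m+8b+1 .
\]

All these graphs have at most $Cm$ vertices and edges. We count the possibilities in four stages.
\begin{enumerate}
\item[(1)] Cutting $\beta$ edges of $K_0/\iota$ leaves a forest with $2\beta$ marked ends. There are at most $C^m$ such forests, and at most $(2\beta)^\beta$ ways to pair the ends.
\item[(2)] There are at most $C^m$ choices for the double cover $K_0$.
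\item[(3)] There are at most $C^m(Cm)^{6b}$ ways to add the remaining vertices and edges.
\item[(4)] Fix a finite $\frac12$-dense subset of $\Sigma_0$. The map $K\to\Sigma\to\Sigma_0$ is homotopic to one that sends vertices into this subset and edges to geodesic segments of length at most $5$. There are at most $C_0^m$ such maps.
\end{enumerate}
These data determine the image of $\pi_1K$ in $\pi_1\Sigma_0$ up to conjugacy. That image is $\pi_1\Sigma$, and it has at most $n$ conjugates. The total is at most $C_0^m\,m^{m+14b}$. Choose $\varepsilon$ so that $14b\le m/2$.
\end{proof}

\head{5.4. Proofs of Theorems C and A and of Corollary D.} Fix $\varepsilon$ small enough for Claims \ref{triang} and \ref{few}. Let $r$ and $s$ be given by Theorem \ref{main}. Put $r_0=\max(r,1000)$ and $s_0=s$.

If $\Sigma_0$ has injectivity radius at least $r_0$, so do all its covers. A cover having a Schottky uniformization with $\delta<s_0$ satisfies the hypothesis of Claim \ref{triang}. By Fact \ref{count} and Claim \ref{few}, the proportion of such covers is at most $C_0^m\,m^{-m/2}$, which tends to zero. This proves Theorem C. Together with Theorem B, it proves Theorem A.

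For Corollary D, take a cover as in Theorem C. Consider all surfaces $K$-quasiconformal to it with $K<s_0$. They form an open set, and all their Schottky uniformizations have $\delta>1$ by Fact \ref{schottky}(iii). Assertion (i) follows from Claim \ref{sign} and Theorem B. For (ii), apply Theorem B to the enclosed domain. For (iii), apply it to a component of the manifold cut along the surface. \qed

\section{Discussion}

\head{6.1. Conformal fillings of a handlebody.} For a fixed handlebody, the boundary conformal classes that extend with $Y>0$ form an open subset of Teichm\"uller space. By Section 2.5, this subset contains the region $\delta<1/2$. By Theorem B, it lies in the region $\delta<1$.

\head{Problem 1.} {\sl Is it equal to the region $\delta<1$?}

\head{6.2. Small genus and higher dimensions.} Our examples come from a counting argument and have large genus.

\head{Problem 2.} {\sl Find the least genus of a Riemann surface all of whose Schottky uniformizations have $\delta>1$.}
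\medskip

The obstruction in Theorem B is conformal, so it cannot distinguish metrics on $S^2$. It also uses the fact that orientable $3$-manifolds are spin.

\head{Problem 3.} {\sl Does every metric on $S^2$ have a fill-in with $R\ge0$ and $H>0$? Are there null-cobordant Riemannian manifolds of dimension at least three with no such fill-in, spin or not?}

\end{document}
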